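\documentclass[11pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{parskip,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Qcal}{\mathcal Q}
\newcommand{\sA}{\mathsf A}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\op}{\mathopen]}
\newcommand{\cl}{\mathclose[}

\title{Generic algebraic independence of the eigenvalues of ellipses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We show in this article that the Laplace eigenvalues of a generic ellipse satisfy no algebraic relation, even when the Dirichlet and Neumann spectra are taken together. Every ellipse is similar to one of the domains
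\[
\Ecal_h=\{(x,y):(hx)^2+y^2<1\},\qquad h\in\op0,1].
\]

\begin{thm}\label{thm:main}
For all but countably many $h\in\op0,1]$, the family consisting of $h$, the Dirichlet eigenvalues of $\Ecal_h$ and the nonzero Neumann eigenvalues of $\Ecal_h$, each repeated according to its multiplicity, is algebraically independent over $\Q$.
\end{thm}

For such $h$, the two spectra are simple and disjoint, and the nonzero frequencies $\sqrt\lambda$ are linearly independent over $\Q$. The word `countably' cannot be replaced by `finitely': the ellipses with a multiple eigenvalue are already dense (Proposition~\ref{prop:dense}).

The two spectra are organized into real-analytic functions of $h>0$ \cite{Kato}. We list these with multiplicity, discard the zero Neumann eigenvalue, and call the others the \emph{branches}. Theorem~\ref{thm:main} follows from a stronger statement about them.

\begin{thm}\label{thm:diff}
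The branches and all of their derivatives are algebraically independent over $\C(h)$.
\end{thm}

The method also applies in higher dimension.

\begin{thm}\label{thm:ellipsoid}
Let $d\geq3$. For almost every ellipsoid in $\R^d$, the semi-axes and the Dirichlet eigenvalues, repeated according to multiplicity, are algebraically independent over $\Q$.
\end{thm}

The closest earlier work is that of Hillairet and Judge \cite{HJ}. They proved that the Dirichlet and Neumann spectra of $\Ecal_h$ are simple outside a countable set of $h$, that multiple eigenvalues occur along a sequence $h_n\to0$, and that almost every ellipsoid in $\R^3$ has simple Dirichlet spectrum. Simplicity excludes the relations $\lambda_i=\lambda_j$, and we exclude all polynomial relations. More recently, Liu and Zhang \cite{LZ} showed that the ratio of the first two Dirichlet eigenvalues of $\Ecal_h$ is strictly monotone. When infinitely many parameters are available, generic simplicity is classical \cite{Uh}. In that setting, independence of the eigenvalues over $\Q$ was obtained by Privat and Sigalotti \cite{PS} for domains, and by F\"urst, Hekkelman and Leimbach \cite{FHL} for metrics. Those proofs rely on a large supply of perturbations, which a one-parameter family does not have.

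We produce such perturbations algebraically. The Taylor coefficients of a branch at the disk are rational functions, over $\Q$, of its value $t$ at the disk. (For the first Dirichlet eigenvalue this is visible in the coefficients computed by Jones \cite{Jones}.) The number $t$ is transcendental by the theorem of Siegel \cite{Siegel} that enters \cite{HJ} through Bourget's hypothesis. A field embedding can therefore send $t$ to infinity while preserving any relation among the branches. For infinite $t$, a branch is a local functional of a Mathieu characteristic value. These characteristic values satisfy no algebraic differential relation, so they can be varied as if they were arbitrary functions.

Two questions are left open. The proof exhibits no particular admissible $h$, and we do not know whether the spectrum of $\Ecal_h$ is simple for every algebraic $h<1$. We also do not treat the Neumann problem for $d\geq3$.

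The paper is organized as follows. In \S\ref{sec:mathieu} we prove the auxiliary statement on dilated Mathieu characteristic values. In \S\ref{sec:radial} we describe how a branch depends on $t$, and in \S\ref{sec:infinity} we construct the variations. We prove Theorems~\ref{thm:main} and~\ref{thm:diff} in \S\ref{sec:ellipses}, and Theorem~\ref{thm:ellipsoid} in \S\ref{sec:ellipsoids}. Appendix~\ref{sec:sep} states the classical facts on separation of variables.

Two elementary remarks are used repeatedly. First, call a nonzero polynomial relation $P$ \emph{minimal} if its total degree in the unknowns is least possible. If an unknown $X$ occurs in such a $P$, then $\partial P/\partial X$ is not a relation. Second, if $\zeta_i$ are distinct nonzero elements of a field of characteristic zero and $Q_i$ are polynomials, then
\begin{equation}\label{eq:exp}
\sum_iQ_i(r)\,\zeta_i^r=0\ \text{ for all large } r\in\N\quad\Longrightarrow\quad\text{every }Q_i=0.
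\end{equation}

\section{A one-dimensional independence result}\label{sec:mathieu}

For $q\in\C$, let $H_q=-\partial_\vt^2+2q\cos2\vt$ act on $2\pi$-periodic functions. It preserves four \emph{classes}, spanned by the $\cos m\vt$ or by the $\sin m\vt$ with $m$ of a given parity. In each class the spectrum of $H_0$ is simple. We call $\alpha=\cos m\vt$ ($m\geq0$) or $\alpha=\sin m\vt$ ($m\geq1$) a \emph{type} of \emph{order} $m$. The eigenvalue of $H_q$ that issues from $\alpha$ is a convergent series $A_\alpha\in m^2+q\,\Q[[q]]$. These are the Mathieu characteristic values $a_m$ and $b_m$. For $n\geq1$ one has \cite[\S28.6]{DLMF}
\begin{equation}\label{eq:gap}
a_n(q)-b_n(q)=\frac{2q^n}{(2^{n-1}(n-1)!)^2}\,(1+O(q)).
\end{equation}
In particular, different types give different germs.

\begin{prop}\label{prop:mathieu}
Let $f_i(z)=A_{\alpha_i}(c_iz)$, $1\leq i\leq N$, be pairwise distinct germs, where $c_i\in\C^*$. Then the $f_i$ and all of their derivatives are algebraically independent over $\C(z)$.
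\end{prop}

The proof requires three lemmas. The first is classical (see \cite[\S28.7]{DLMF}).

\begin{lem}\label{lem:cont}
The germ $A_\alpha$ continues analytically along every path avoiding a closed discrete subset of $\C$ that does not contain $0$. Continuation within $|q|\leq R$, $R\geq1$, gives finitely many determinations. They are bounded by $C_\alpha R^2$, and those at $q=0$ are again characteristic values. Moreover, $A_\alpha$ is transcendental over $\C(q)$.
\end{lem}

\begin{proof}
We work in the class of $\alpha$ and may assume $R\geq m$. For $|q|\leq R$, the spectrum lies in the disks $|A-n^2|\leq2R$. Those with indices $n$ and $n+2$ are disjoint when $n\geq R$. Hence the eigenvalues issuing from $n<R+2$ are $O(R^2)$ and are the roots of a monic polynomial with holomorphic coefficients, whose discriminant is nonzero at $q=0$. The other eigenvalues remain simple. This proves all but the last assertion.

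If $A_\alpha$ were algebraic, the sum of its determinations would be entire and $O(|q|^2)$, hence a polynomial. Along the real axis, each determination is an eigenvalue of fixed rank of a Sturm--Liouville problem on $[0,\pi/2]$. By min-max it is asymptotic to $-2|q|$ as $q\to\pm\infty$. No polynomial is asymptotic to a nonzero multiple of $|q|$ at both ends.
\end{proof}

For $\nu\notin\Z$, let $a(\nu,q)$ be the eigenvalue of $(\nu-\ii\partial_\vt)^2+2q\cos2\vt$, on $\pi$-periodic functions, that equals $\nu^2$ at $q=0$. It is even in $\nu$ and in $q$. By perturbation theory, its Taylor coefficients in $q$ are rational functions of $\nu$ with poles only at integers. These poles come from expanding a square root, as is familiar in the physics literature \cite{GMS}.

\begin{lem}[Poles]\label{lem:poles}
Let $n\geq1$ be an integer, and write $a(n+\eta,q)=\sum_{j\in\Z}\eta^{-j}\phi_j(q)$ in $\C((\eta))[[q]]$. For $j\geq1$, the order of $\phi_j$ is at least $(j+1)n$, with equality if $j$ is odd. Moreover $a_n\equiv b_n\equiv\phi_0$ modulo $q^n$.
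\end{lem}

\begin{proof}
For $\nu=n+\eta$ and small $(\eta,q)$, the operator has two eigenvalues near $n^2$. Write them as $\tau\pm\sqrt\Gamma$, with $\tau$ and $\Gamma$ holomorphic in $(\eta,q)$. They equal $(n\pm\eta)^2$ when $q=0$, and $a_n(q),b_n(q)$ when $\eta=0$. The spectrum is invariant under $\nu\mapsto2n-\nu$, so $\Gamma$ is even in $\eta$. Thus
\[
\Gamma=\eta^2\Gamma_1(\eta,q)+\Gamma_0(q),\qquad \Gamma_1(0,0)=4n^2,\qquad\Gamma_0=\tfrac14(a_n-b_n)^2,
\]
and
\[
a(n+\eta,q)=\tau+\sum_{k\geq0}\binom{1/2}{k}\,\Gamma_1^{1/2-k}\,\Gamma_0^k\,\eta^{1-2k}.
\]
By \eqref{eq:gap}, $\Gamma_0$ has order exactly $2n$. Since $\tau(0,q)=(a_n+b_n)/2$, the lemma follows.
\end{proof}

\begin{lem}[Escape to high orders]\label{lem:escape}
Let the $f_i$ be as in Proposition~\ref{prop:mathieu}. For every $M$, there is a loop based at $0$ along which $(f_i)_i$ continues to $(A_{\alpha_i'}(c_iz))_i$, where the orders $n_i$ of the $\alpha_i'$ exceed $M$ and the pairs $(n_i,c_i^2)$ are distinct.
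\end{lem}

\begin{proof}
We use an auxiliary polynomial, as in transcendence theory. Suppose that the statement fails for some $M$. We may take $M$ to be an integer larger than $N^2+3N$. There are at most $N(2M+1)$ germs $g=A_\alpha(c_iz)$ with $\alpha$ of order at most $M$. Choose an integer $L\geq1$ with $(L+1)^2>N(2M+1)ML$. By linear algebra, there is a nonzero $Q\in\C[z,X]$, of degree at most $L$ in each variable, such that $Q(z,g(z))=O(z^{ML})$ for each of these germs. Set
\[
\Psi=z^{-ML}\prod_iQ(z,f_i)\prod_{i<j}(f_i-f_j)^L.
\]
This germ is nonzero, because the $f_i$ are transcendental and distinct.

Every determination of $\Psi$ is holomorphic at $0$. Indeed, if some $n_i\leq M$, this follows from the choice of $Q$. Otherwise two pairs $(n_i,c_i^2)$ and $(n_j,c_j^2)$ coincide. Since $\phi_0$ is even, Lemma~\ref{lem:poles} then shows that the continuation of $f_i-f_j$ is $O(z^M)$.

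The largest modulus of the finitely many determinations of $\Psi$ in $|z|\leq R$ is therefore subharmonic. By Lemma~\ref{lem:cont}, it is at most $CR^{(3N+N^2-M)L}$ on $|z|=R$. Letting $R\to\infty$ gives $\Psi=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mathieu}]
Put $\theta=z\,d/dz$, and suppose that a nonzero $P\in\C[z][X_{il}]$ vanishes at $X_{il}=\theta^lf_i$.

\emph{Step 1: replacing the orders by variables.} Let $n^{(M)}\in\N^N$ be the orders given by Lemma~\ref{lem:escape}. Let $R_k(\nu_1,\dots,\nu_N)$ be the coefficient of $z^k$ in $P(\theta^la(\nu_i,c_iz))$. It is a rational function whose denominator is a product of factors $\nu_i-j$, $j\in\Z$. The relation persists under continuation, so Lemma~\ref{lem:poles} gives $R_k(n^{(M)})=0$ for $M>k$.

The Zariski closures of the tails of the sequence $(n^{(M)})$ stabilize, and the numerators of all the $R_k$ vanish on the limiting set. One of its irreducible components contains infinitely many $n^{(M)}$, hence two that differ in every coordinate. Any two points of an irreducible variety lie on an irreducible curve in that variety \cite[\S6]{Mumford}. In the function field of such a curve, the $\nu_i$ are nonconstant, the pairs $(\nu_i^2,c_i^2)$ are distinct, and the series $g_i=a(\nu_i,c_iz)$ satisfy the relation $P$.

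Replace $P$ by a minimal relation over $\C[z]$ among the $\theta^lg_i$, and drop the indices $i$ that do not occur in it. Put $P_{il}=\partial P/\partial X_{il}$. For each $i$, some $P_{il}(g)$ is nonzero.

\emph{Step 2: choosing a pole.} Regard the $\nu_i$ as convergent Puiseux series in $x=\nu_1$, for large real $x$. Those that are not real, or are bounded, take no integer value for large $x$. After changes of sign, the others tend to $+\infty$, and any two of them are either identical or eventually strictly ordered. Let $\nu_*$ be the smallest, and let $J=\{i:\nu_i=\nu_*\}$. The $c_i^2$, $i\in J$, are distinct.

Let $v$ be the least order in $z$ of the $P_{il}(g)$ with $i\in J$, and let $\pi_{il}(x)$ be their coefficients of $z^v$. Take a large prime $n>v$, and let $x_*$ be the point where $\nu_*=n$. If $n$ is large enough, then:
\begin{itemize}
\item the $c_i^{2n}$, $i\in J$, are distinct;
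\item the $\pi_{il}(x_*)$ are finite and not all zero, and every $\nu_i'(x_*)$ is nonzero;
\item for $i\notin J$, the number $\nu_i(x_*)$ is either not an integer or an integer larger than $n$.
\end{itemize}

\emph{Step 3: extracting a coefficient.} Expand in the local coordinate $\eta=\nu_*-n$ and write
\[
g_i=g_i^++g_i^-,\qquad g_i^+\in\C[[\eta,z]],\qquad g_i^-=\sum_{j\geq1}\eta^{-j}g_{ij}(z).
\]
By Lemma~\ref{lem:poles}, the order of $g_{ij}$ is at least $(j+1)n$ if $i\in J$, and at least $(j+1)(n+1)$ if $i\notin J$. For $i\in J$, the leading term of $g_{i,2k-1}$ is $\gamma_k(c_iz)^{2kn}$, with $\gamma_k\neq0$ independent of $i$. Taylor's formula gives
\[
0=P(g^+)+\sum_{i,l}P_{il}(g^+)\,\theta^lg_i^-+(\text{terms of degree at least $2$ in the }\theta^lg_i^-).
\]
For $k\geq n$, we take the coefficient of $\eta^{1-2k}z^{2kn+v}$. The first term has no pole. In a term with $r$ polar factors, the coefficient of $\eta^{-j}$ has order at least $(j+r)n$. Since $v<n$, the terms with $r\geq2$ do not contribute. By the bounds above, neither do the $g_{ij}$ with $j>2k-1$ or with $i\notin J$. Finally, $P_{il}(g^+)\equiv P_{il}(g)$ modulo $z^{2n}$. We are left with
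\[
\sum_{i\in J}\Big(\sum_l\pi_{il}(x_*)\,(2kn)^l\Big)\,(c_i^{2n})^k=0\qquad(k\geq n),
\]
which contradicts \eqref{eq:exp}.
\end{proof}

\section{The radial equation near the disk}\label{sec:radial}

Put $\rho=(1-h)/(1+h)$. The ellipse $(1-\rho)\Ecal_h$ has semi-axes $1\pm\rho$, and a branch $\lambda(h)$ becomes
\[
\Lambda(\rho)=(1-\rho)^{-2}\lambda(h),\qquad-1<\rho<1.
\]
We use this normalization from now on. The change is rational, so it does not affect Theorem~\ref{thm:diff}.

Fix a branch $\Lambda$ and put $t=\Lambda(0)$. By Appendix~\ref{sec:sep}, the number $t$ is transcendental, and $\Lambda$ has a type $\alpha$, of order $m$, with the following property. Let $A=A_\alpha$, and let $\Theta(\vt,q)$ be the corresponding eigenfunction of $H_q$. For $q>0$ define $Y(s,q)=\Theta(\ii\mu,q)$, where $s=qe^{2\mu}$. Then
\begin{equation}\label{eq:radial}
D^2Y+VY=0,\qquad D=2s\,\partial_s,\qquad V=s+\frac{q^2}s-A(q).
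\end{equation}
For $0<\rho<1$, the function $Y$ (Dirichlet case) or $DY$ (Neumann case) vanishes at $(s,q)=(\Lambda,\rho\Lambda)$. We denote the separation constant by $\sA(\rho)=A(\rho\Lambda(\rho))$.

Define
\[
M_k(q)=\frac{\int_0^{2\pi}\Theta^2\cos2k\vt\,d\vt}{\int_0^{2\pi}\Theta^2\,d\vt},\qquad\beta(s,q)=\sum_{k\geq1}q^{k-1}M_k(q)\,s^{-k}.
\]
The $M_k$ are holomorphic and uniformly bounded in a disk $|q|<q_0$, so $\beta$ is holomorphic there for $|s|>|q|$. Perturbation theory shows that $M_k\in\Q[[q]]$. The next lemma is an explicit instance of the usual equations for a deformation that preserves monodromy.

\begin{lem}\label{lem:deform}
Let $Y$ be any family of solutions of \eqref{eq:radial}. Then $\partial_qY-\beta DY+\frac12(D\beta)Y$ also solves \eqref{eq:radial}. For small $q>0$, the particular family $Y$ defined above may be multiplied by a nonvanishing function of $q$ so that
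\begin{equation}\label{eq:deform}
\partial_q\begin{pmatrix}Y\\DY\end{pmatrix}=\mathcal B\begin{pmatrix}Y\\DY\end{pmatrix},\qquad
\mathcal B=\begin{pmatrix}-\frac12D\beta&\beta\\-V\beta-\frac12D^2\beta&\frac12D\beta\end{pmatrix}.
\end{equation}
\end{lem}

\begin{proof}
The Feynman--Hellmann formula gives $A'=2M_1$. With $U=A-2q\cos2\vt$, we have $(\Theta^2)'''+4U(\Theta^2)'+2U'\Theta^2=0$. Integration against $\sin2k\vt$ yields
\[
(2k+1)\,qM_{k+1}=2k(A-k^2)M_k-(2k-1)\,qM_{k-1}\qquad(k\geq1).
\]
The operator $\mathcal L=\frac12D^3+2VD+(DV)$ satisfies
\[
\mathcal Ls^{-k}=-(4k-2)s^{1-k}+4k(A-k^2)s^{-k}-(4k+2)q^2s^{-k-1}.
\]
Together these identities give $\mathcal L\beta=2q/s-A'=\partial_qV$. For a family of solutions $Y$, differentiation gives
\[
(D^2+V)\,\partial_qY=-(\partial_qV)Y,\qquad(D^2+V)\big(\beta DY-\tfrac12(D\beta)Y\big)=-(\mathcal L\beta)Y.
\]
The first assertion follows.

For the particular family, the new solution is $2\pi\ii$-periodic in $\mu$. By \eqref{eq:gap}, $A(q)$ is a simple eigenvalue of $H_q$ for small $q\neq0$. The new solution is thus $Y$ times a function of $q$, and renormalizing $Y$ makes it zero. This is the first row of \eqref{eq:deform}. Applying $D$ gives the second.
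\end{proof}

We deduce two descriptions of $\Lambda$, adapted respectively to finite and to infinite values of $t$.

\begin{prop}\label{prop:finite}
We have $\Lambda\in\Q(t)[[\rho]]$. There is $F(T;x,\rho)\in\Q[T][[x,\rho]]$ such that
\[
F(t;\Lambda/t-1,\rho)=0,
\]
and such that the series $F(t_0;x,0)$ is nonzero for every $t_0\in\C$.
\end{prop}

\begin{proof}
The linear system \eqref{eq:deform} extends $(Y,DY)$ holomorphically, as a nonvanishing vector, to a neighborhood of $(s,q)=(t,0)$. The function $Z=Y(\cdot,0)$ solves $D^2Z+(s-m^2)Z=0$. Letting $\rho\to0$ in the boundary condition, we may normalize $(Z,DZ)(t)$ to be $(0,1)$ in the Dirichlet case and $(1,0)$ in the Neumann case.

Substitute $s=t(1+x)$ and $q=\rho s$. Then $D=2(1+x)\partial_x$ at $q=0$, so $Z\in\Q[t][[x]]$. At fixed $s$, the system in $\rho$ has the matrix $s\,\mathcal B(s,\rho s)$. Its entries lie in $\Q[s][[\rho]]$, because
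\[
s\,D^j\beta=\sum_{k\geq1}(-2k)^j\rho^{k-1}M_k(\rho s),\qquad V=s+\rho^2s-A(\rho s).
\]
Hence $Y$ and $DY$ belong to $\Q[t][[x,\rho]]$. Let $F$ be the one that vanishes on the boundary, with $t$ replaced by $T$. Then $\partial_xF(T;0,0)$ equals $\frac12$ or $\frac12(m^2-T)$. It is nonzero at $T=t$, and so $\Lambda\in\Q(t)[[\rho]]$.

The series $F(t_0;x,0)$ can vanish only in the Neumann case with $Z\equiv1$, which forces $t_0=m=0$. If $m=0$, then $M_k(0)=0$ for $k\geq1$, so $s\,\mathcal B(s,\rho s)$ vanishes at $s=0$. In the Neumann case with $m=0$, the series $F$ is thus divisible by $T$. We replace it by $F/T$, whose $x$-derivative at the origin is $-\frac12$.
\end{proof}

Since $t$ is transcendental, we may regard $\Q(t)$ as a subfield of $\Q((1/t))$.

\begin{prop}\label{prop:infinite}
There is a series
\[
\Sigma(t,X,q)=t+m^2-X+\sum_{k\geq1}\Sigma_k(X,q)\,t^{-k},\qquad\Sigma_k\in\Q[X,q],
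\]
such that $\Lambda=\Sigma(t,A(\rho\Lambda),\rho\Lambda)$ in $\Q((1/t))[[\rho]]$.
\end{prop}

\begin{proof}
Let $(W,\tilde\beta)$ be $(Y,\beta)$ in the Dirichlet case and $(DY,\ \beta+D^2\beta/(2V))$ in the Neumann case. By \eqref{eq:deform},
\begin{equation}\label{eq:transport}
\partial_qW=\tilde\beta\,DW\mp\tfrac12(D\beta)W.
\end{equation}
Write $\Lambda=S(\rho\Lambda)$, with $S\in\Q(t)[[q]]$. Differentiating $W(S(q),q)=0$ gives $S'=-2S\tilde\beta(S,q)$, where $\tilde\beta\in\Q(s)[[q]]$. We construct a first integral of this equation.

Put $r=\sqrt s$. Equation \eqref{eq:radial} has the formal solutions
\[
Y_\pm=e^{\pm\ii r}r^{-1/2}\sum_{k\geq0}y_k\,(\pm\ii r)^{-k},\qquad2(k+1)y_{k+1}=\big((k+\tfrac12)^2-A\big)y_k-q^2y_{k-2},
\]
with $y_0=1$ and $y_{-1}=y_{-2}=0$. Thus $y_k\in\Q[A,q]$. By the computation in Lemma~\ref{lem:deform}, $\partial_qY_\pm-\beta DY_\pm+\frac12(D\beta)Y_\pm$ is a formal solution of the same shape. Its leading coefficient is zero because $\beta=O(1/s)$, so it vanishes by the recurrence. Hence the corresponding $W_+$ and $W_-$ both satisfy \eqref{eq:transport}.

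Let $\phi=\frac1{2\ii}\log(W_+/W_-)$, with its constant term omitted. Then $\partial_q\phi=\tilde\beta\,D\phi$. The series $\phi$ is odd in $r$ and begins with $r+(A+c)/(2r)$, where $c=-\frac14$ in the Dirichlet case and $c=\frac34$ in the Neumann case. Therefore
\[
\phi^2=\mathcal T(s,A(q),q),\qquad\mathcal T(s,X,q)\in s+X+c+s^{-1}\Q[X,q][[1/s]].
\]
The two differential equations show that $\mathcal T(S(q),A(q),q)$ is constant, equal to $\mathcal T(t,m^2,0)$. We obtain $\Sigma$ by solving $\mathcal T(\Sigma,X,q)=\mathcal T(t,m^2,0)$ in powers of $1/t$.
\end{proof}

\section{Sending an eigenvalue of the disk to infinity}\label{sec:infinity}

Let $\Lambda_1,\dots,\Lambda_N$ be different members of the list of branches. We attach the index $i$ to the objects of \S\ref{sec:radial}. Let $k_0\subset\C$ be a finitely generated field that contains the $t_i$. Let $\Kcal\subset k_0((\rho))$ be the field generated over $k_0(\rho)$ by the $\Lambda_i$, the $\sA_i$ and their derivatives.

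\begin{prop}[Variations]\label{prop:var}
There are an algebraically closed differential field $\Fcal\supset\Kcal$, a nonempty set $I\subset\{1,\dots,N\}$, and derivations $\delta_r$ $(r\in\N)$ of $\Fcal$ with the following properties.
\begin{enumerate}
\item Each $\delta_r$ commutes with $d/d\rho$, vanishes on $k_0(\rho)$, and annihilates $\Lambda_i$ and $\sA_i$ for $i\notin I$.
\item For $i\in I$, we have $\delta_r\Lambda_i=E_i\,\zeta_i^r$ and $\delta_r\sA_i=E_i^*\,\zeta_i^r$, where $E_i,E_i^*,\zeta_i\in\Fcal$ do not depend on $r$.
\item The $\zeta_i$ are pairwise distinct, $d\zeta_i/d\rho\neq0$, and $E_i\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The embedding.} Complete $t_1$ to a transcendence basis of $k_0$ over $\Q$. Send $t_1$ to $1/u$, and send the other elements of the basis to themselves. This extends to an embedding of $k_0$ in the field of Puiseux series in $u$, which is algebraically closed. After replacing $u$ by a root of $u$, the image lies in $\C((u))$. We apply the embedding to coefficients, and identify $\Kcal$ with a differential subfield of $\C((u))((\rho))$.

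Let $e\geq1$ be the largest order of a pole of the $t_i$. Put $\rho=u^ez$, and let $c_i\in\C$ be the value of $u^et_i$ at $u=0$. Renumber so that $c_1\neq0$. Let $\Kcal_0$ be the fraction field of $\C[z][[u]]$. It contains $k_0(\rho)$ and $\C[[u,\rho]]$.

\emph{Indices without a pole.} Suppose that $t_i\in\C[[u]]$. By Proposition~\ref{prop:finite} and Weierstrass division, the ring $\C[[u,x,\rho]]/(F_i(t_i;x,\rho))$ is a finite module over $\C[[u,\rho]]$. The substitution $x=\Lambda_i/t_i-1\in\rho\,\C((u))[[\rho]]$ is a homomorphism on this ring. Its image contains $\Lambda_i=t_i(1+x)$ and $\sA_i=A_i(\rho t_i(1+x))$. These two elements are therefore algebraic over $\Kcal_0$.

\emph{Indices with a pole.} If $t_i$ has a pole, then Proposition~\ref{prop:infinite} shows that $q_i=\rho\Lambda_i$ satisfies
\begin{equation}\label{eq:fixed}
q_i=z\,U_i(A_i(q_i),q_i),\qquad U_i(X,q):=u^e\,\Sigma_i(t_i,X,q)\in\C[X,q][[u]].
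\end{equation}
Here $\Sigma_i$ is the series $\Sigma$ of the branch $\Lambda_i$, so that $U_i=c_i+O(u)$ and $\partial_XU_i=-u^e+O(u^{e+1})$. Equation \eqref{eq:fixed} has a unique solution in $z\,\C((u))[[z]]$, and it can be computed recursively in powers of $u$. Thus $q_i=c_iz+O(u)$, and each coefficient of $q_i$ or of $\sA_i$, as a series in $u$, is a polynomial in $z$ and the $A_i^{(l)}(c_iz)$. In particular, $\Lambda_i,\sA_i\in\Kcal_0$ if $c_i=0$.

\emph{The derivations.} For $c_i\neq0$, put $f_i(z)=A_i(c_iz)$ and $\zeta_i=q_i/c_i=z+O(u)$. Let $f=f_1$ and $I=\{i:c_i\neq0,\ f_i=f\}$. Let $\mathcal D\subset\C[[z]]$ be the ring generated over $\C[z]$ by the $f_i$ and their derivatives. By Proposition~\ref{prop:mathieu}, it is a polynomial ring in the derivatives of the distinct $f_i$. We may thus define a $\C[z]$-linear derivation of $\mathcal D$ by
\[
\delta_rf^{(l)}=(z^r)^{(l)},\qquad\delta_rf_i^{(l)}=0\quad\text{if }f_i\neq f.
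\]
It commutes with $d/dz$. Extend it to $\mathcal D[[u]]$ coefficient by coefficient, and then to an algebraic closure $\Fcal$ of the fraction field of $\mathcal D[[u]]$. By the two preceding paragraphs we may take $\Fcal\supset\Kcal$. The derivation $\delta_r$ annihilates every element algebraic over $\Kcal_0$, and (1) follows.

Let $i\in I$. Then $\sA_i=f(\zeta_i)=\sum_lf^{(l)}(z)(\zeta_i-z)^l/l!$, and so
\[
\delta_r\sA_i=\zeta_i^r+f'(\zeta_i)\,\delta_r\zeta_i.
\]
Applying $\delta_r$ to \eqref{eq:fixed} gives
\[
\big(c_i-z\,f'(\zeta_i)\,\partial_XU_i-z\,c_i\,\partial_qU_i\big)\,\delta_r\zeta_i=z\,(\partial_XU_i)\,\zeta_i^r.
\]
The factor on the left is $c_i+O(u)$, and $\partial_XU_i\neq0$. Since $\Lambda_i=c_i\zeta_i/\rho$, this proves (2) with $E_i\neq0$. Also $d\zeta_i/dz=1+O(u)\neq0$.

Finally, suppose that $\zeta_i=\zeta_j$ with $i,j\in I$, so that $\Lambda_i/c_i=\Lambda_j/c_j$. By Proposition~\ref{prop:infinite}, both $d\Lambda_i/dz$ and $d\Lambda_j/dz$ equal $-f'(z)+O(u)$. Hence $c_i=c_j$, and so $\Lambda_i=\Lambda_j$ and $A_i=A_j$. Different branches of the same type are different functions (Appendix~\ref{sec:sep}). Therefore $i=j$.
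\end{proof}

\section{Independence and multiplicity for ellipses}\label{sec:ellipses}

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
Suppose that $P\in\C[\rho][X_{il}]$ is a minimal relation among the $\Lambda_i^{(l)}$, and keep only the branches that occur in it. Let $P_{il}$ be the value of $\partial P/\partial X_{il}$ on the branches. For each $i$, some $P_{il}$ is nonzero. Choose $k_0$ to contain the coefficients of $P$, and apply the derivations of Proposition~\ref{prop:var}:
\[
\sum_{i\in I}\sum_lP_{il}\,\big(E_i\zeta_i^r\big)^{(l)}=0\qquad(r\in\N).
\]
The expression $(E_i\zeta_i^r)^{(l)}$ is $\zeta_i^r$ times a polynomial in $r$ of degree $l$, with leading coefficient $E_i(\zeta_i'/\zeta_i)^l\neq0$. Each inner sum is therefore $\zeta_i^r$ times a nonzero polynomial in $r$. This contradicts \eqref{eq:exp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:diff}, a nonzero polynomial over $\Q$ in $h$ and finitely many branches is a nonzero analytic function of $h>0$. It has countably many zeros, and there are countably many such polynomials.
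\end{proof}

The next statement shows that the exceptional set is dense. It sharpens the crossing argument of \cite{HJ}, which gives a sequence tending to $0$.

\begin{prop}\label{prop:dense}
For each of the two boundary conditions, the set of $h$ such that $\Ecal_h$ has a multiple eigenvalue is dense in $\op0,1]$.
\end{prop}

\begin{proof}
We use Appendix~\ref{sec:sep} with $p=(h^{-2},1)$ and $h<1$. For $\lambda>0$, write $\Pcal=\lambda(\gamma-\xi)$. We have $0\leq\gamma\leq p_1$, since $\Pcal/\Pi$ must be positive somewhere on each of the two intervals. By Sturm comparison, as $\lambda\to\infty$, the numbers of zeros satisfy
\[
n_j=\frac{\sqrt\lambda}{2\pi}\left(\int_{p_{j+1}}^{p_j}\Big(\frac{\gamma-\xi}{\Pi(\xi)}\Big)_+^{1/2}d\xi+o(1)\right),
\]
uniformly in $\gamma$. For the labels $(0,2k)$ with $k\to\infty$, the condition $n_1=0$ forces $\gamma\to p_1$, and then $\sqrt\lambda\sim\pi k$. For the labels $(2m,0)$ with $m\to\infty$, we find $\gamma\to0$ and $\sqrt\lambda\sim\pi m/\ell(h)$, where $4\ell(h)$ is the perimeter of $\Ecal_h$.

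Let $0<h_1<h_2<1$, so that $\ell(h_2)<\ell(h_1)$. Let $m,k\to\infty$ with $m/k$ tending to a point of $\op\ell(h_2),\ell(h_1)\cl$. The difference of the two branches eventually has opposite signs at $h_1$ and $h_2$, so it vanishes in between.
\end{proof}

\section{Ellipsoids}\label{sec:ellipsoids}

We prove Theorem~\ref{thm:ellipsoid} by stretching $d-2$ of the axes; for $d=3$ this is the degeneration used in \cite{HJ}. We keep the notation of Appendix~\ref{sec:sep}. Fix $0<\omega_1<\dots<\omega_{d-2}$ and $0<\rho<1$. For small $\eps>0$, set
\begin{equation}\label{eq:axes}
p_j=(\eps\omega_j)^{-2}\quad(j\leq d-2),\qquad p_{d-1}=(1+\rho)^2,\qquad p_d=(1-\rho)^2.
\end{equation}
We call the interval $\op p_{j+1},p_j\cl$ \emph{long} if $j\leq d-2$, and \emph{short} otherwise. A label consists of $(l_1,\dots,l_{d-2})$ and a Dirichlet branch $\Lambda$ of the ellipse. We parametrize $\Pcal$ by $(A,B,\kappa)\in\R^2\times\R^{d-2}$ through
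\[
G(\xi):=\frac{\Pcal(\xi)}{\prod_{j\leq d-2}(p_j-\xi)}=-A-B(\xi-1-\rho^2)+\eps\sum_{j\leq d-2}\frac{\kappa_j\,\xi^2}{p_j-\xi}.
\]
The eigenvalue is then $\lambda=B+\eps\sum\kappa_j$. Let $\Qcal=\Q(\omega)[\rho^{\pm1},A,B^{\pm1/2},\kappa]$. If $\tilde\rho=\rho+O(\eps)$ is a formal series and $\psi$ belongs to a differential field, we write $\psi(\tilde\rho)=\sum_k\psi^{(k)}(\tilde\rho-\rho)^k/k!$. The map $\psi\mapsto\psi(\tilde\rho)$ is a ring homomorphism.

\begin{lem}[The short intervals]\label{lem:short}
There are $\tilde A,\tilde B,\tilde\rho\in\Qcal[[\eps]]$ with the following properties.
\begin{enumerate}
\item They equal $A,B,\rho$ modulo $\eps^2$, and do not involve $\kappa$ modulo $\eps^3$. The coefficient of $\eps^3$ in $\tilde\rho$ is $\frac{\rho(\rho^2-1)}{3B}\sum\kappa_j\omega_j^2$.
\item Fix a Dirichlet branch $\Lambda$. For bounded $\kappa$ and small $\eps$, the conditions that its label imposes on the two short intervals have a solution $(A,B)$, analytic in $(\kappa,\eps)$ and equal to $(\sA(\rho),\Lambda(\rho))$ at $\eps=0$. Its Taylor series in $\eps$ satisfies
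\begin{equation}\label{eq:short}
\tilde A=\sA(\tilde\rho),\qquad\tilde B=\Lambda(\tilde\rho).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Put $\xi=1+\rho^2-2\rho\cos2\vt$. The short intervals become the segments $[0,\pi/2]$ and $[0,\vt_0]$, where $\vt_0$ is imaginary and $e^{2\ii\vt_0}=\rho$. Let $w=\prod(1-\eps^2\omega_j^2\xi)$. With primes denoting $\vt$-derivatives, $y=w^{1/4}Y$ solves $y''+Wy=0$, where
\[
W=U-\frac{(w^{1/4})''}{w^{1/4}}-\eps^3\sum_j\frac{\kappa_j\omega_j^2\,\xi^2}{1-\eps^2\omega_j^2\xi},\qquad U=A-2\rho B\cos2\vt.
\]
At $\eps=0$ this is the separated equation of the ellipse. The analytic solution in (2) comes from the implicit function theorem and \eqref{eq:jac}.

We now make a formal Liouville transformation. We seek $\varphi=\vt+\sum_{k\geq2}\eps^kv_k$, with $v_k$ in the $\Qcal$-span of the $\sin2r\vt$, and series $\tilde A=A+O(\eps^2)$ and $\tilde q=\rho B+O(\eps^2)$, such that
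\[
W=\varphi'^2\,(\tilde A-2\tilde q\cos2\varphi)+\tfrac12\{\varphi,\vt\}.
\]
Here $\{\varphi,\vt\}$ is the Schwarzian derivative. At order $\eps^k$, this prescribes
\[
\tfrac12v_k'''+2Uv_k'+U'v_k+\tilde A_k-2\tilde q_k\cos2\vt
\]
to be a known polynomial in $\cos2\vt$ over $\Qcal$. For $r\geq1$, the operator acting on $v_k$ sends $\sin2r\vt$ to $-2(2r+1)\rho B\cos2(r+1)\vt$ plus cosines of lower frequency. The equation is thus uniquely solvable. At order $\eps^3$ the known polynomial is $-\xi^2\sum\kappa_j\omega_j^2$, and so $v_3=\frac{\rho}{3B}(\sum\kappa_j\omega_j^2)\sin2\vt$. Set $\tilde\rho=e^{2\ii\varphi(\vt_0)}$ and $\tilde B=\tilde q/\tilde\rho$. Since $2\ii\sin2r\vt_0=\rho^r-\rho^{-r}$, we obtain (1).

Truncate these series at any order $\eps^n$. As a function of $\varphi$, the product $\varphi'^{1/2}y$ solves Mathieu's equation with parameters $(\tilde A,\tilde q)$, up to an error $O(\eps^n)$ in the potential. The map $\varphi$ commutes with the reflections about $0$ and $\pi/2$, so the parity conditions are preserved. The Dirichlet condition moves to the point associated with the ellipse of parameter $\tilde\rho$. By \eqref{eq:jac} for that ellipse, \eqref{eq:short} holds up to $O(\eps^n)$.
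\end{proof}

\begin{lem}[The long intervals]\label{lem:long}
For each label, there are series $K_j\in\Qcal[[\eps]]$ with constant terms $(2l_j+1)\omega_j\sqrt B$ such that the following holds. The parameters $(A,B,\kappa)$ of this label have an asymptotic expansion in powers of $\eps$, which is the formal solution of \eqref{eq:short} and
\begin{equation}\label{eq:long}
\kappa_j=K_j\qquad(j\leq d-2).
\end{equation}
\end{lem}

\begin{proof}
Put $\kappa_j^0=(2l_j+1)\omega_j\sqrt\Lambda>0$, and let $(A,B,\kappa)$ range over a small neighborhood of $(\sA,\Lambda,\kappa^0)$. With the other parameters fixed, the equation on the $j$-th long interval is a Sturm--Liouville problem with spectral parameter $\kappa_j$ and positive weight. Let $\hat K_j$ be its eigenvalue with the prescribed endpoint conditions and number of zeros. It is continuous in the other parameters.

Write $\xi=p_j(1-x^2)$, and cut the interval at a small fixed $x=x_0$. Since $A_\alpha(q)>-2q$ for $q>0$, we have $A+2\rho B>0$. Hence $A+B(\xi-1-\rho^2)\geq c\,\xi$ for $\xi\geq p_{d-1}$, with $c>0$. On $\op p_{j+1},p_j(1-x_0^2)]$, the terms of the sum in $G$ are $O(\eps\xi)$ for indices at most $j$, and are negative for the other indices. So $\Pcal/\Pi<0$ on this piece when $\kappa_j$ is bounded above and $\eps$ is small. The Dirichlet and Neumann eigenvalues of this piece therefore tend to $+\infty$.

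On the other piece, extended by parity to $|x|\leq x_0$, the equation reads
\[
-\eps^2\omega_j^2\,(1+O(\eps^2))\,\big(Y_{xx}+O(x)Y_x\big)+\Big(\frac{Bx^2}{1-x^2}+O(\eps x^2)\Big)Y=\eps\kappa_jY.
\]
It is invariant under $x\mapsto-x$. Its coefficients are analytic in $(x,\eps)$, with Taylor coefficients in $\Qcal$. This is a semiclassical problem with one nondegenerate well, and the harmonic approximation applies \cite[Chapter~4]{DS}. It states that the eigenvalue of rank $l_j$ has a complete asymptotic expansion, uniform in the parameters and given by the formal perturbation series of the harmonic oscillator. The eigenfunctions are exponentially small at $\pm x_0$, so the expansion is the same for the Dirichlet and Neumann conditions there. By parity, only integer powers of $\eps$ occur. This defines $K_j$, and Dirichlet--Neumann bracketing gives $\hat K_j\sim K_j$.

Insert the solution $(A,B)$ of Lemma~\ref{lem:short}. For small $\eps$, the continuous map $\kappa\mapsto(\hat K_j)_j=\kappa^0+O(\eps)$ sends a small closed ball centered at $\kappa^0$ into itself. It has a fixed point by Brouwer's theorem. By the uniqueness in Klein's theorem, this fixed point gives the polynomial $\Pcal$ of our label. The constant term of the map does not depend on $\kappa$, so repeated substitution yields the asymptotic expansion.
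\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ellipsoid}]
The labelled eigenvalues are analytic on the connected set $p_1>\dots>p_d>0$, and a nonzero analytic function vanishes on a null set. It thus suffices to show that they are algebraically independent over $\C(p_1,\dots,p_d)$.

Suppose not. Restrict a relation to the points $\tau p$, with $p$ as in \eqref{eq:axes}, and recall that $\lambda(\tau p)=\lambda(p)/\tau$. For almost every $(\tau,\omega)$, the restricted relation is nontrivial and the $\omega_j^3$ are linearly independent over $\Q$. Fix such a pair. We obtain a relation over $\C[\rho,\eps]$ among the asymptotic series $\lambda_1,\dots,\lambda_n$ of finitely many labels. Take a minimal relation $P$ among these series, and keep only the series that occur in it.

Let $\Lambda_1,\dots,\Lambda_N$ be the ellipse branches that appear in their labels, and let $\Lambda_{i(b)}$ be the branch of $\lambda_b$. Apply Proposition~\ref{prop:var}, with $k_0$ containing the $\omega_j$ and the coefficients of $P$. Equations \eqref{eq:short} and \eqref{eq:long} determine $(A,B,\kappa)$ recursively in $\Kcal(\sqrt{\Lambda_1},\dots,\sqrt{\Lambda_N})[[\eps]]$, which we embed in $\Fcal[[\eps]]$. We let $\delta_r$ act on coefficients. Denote by $\tilde\rho_b$ the value of $\tilde\rho$ for the label of $\lambda_b$.

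If $i(b)\notin I$, then $\delta_r\lambda_b=0$. Suppose that $i=i(b)\in I$. For $\psi\in\Fcal$ we have
\[
\delta_r\big(\psi(\tilde\rho_b)\big)=(\delta_r\psi)(\tilde\rho_b)+\psi'(\tilde\rho_b)\,\delta_r\tilde\rho_b.
\]
Applying $\delta_r$ to \eqref{eq:short} and \eqref{eq:long} therefore gives a linear system for $\delta_r(A,B,\kappa)$. Its matrix is independent of $r$ and unipotent modulo $\eps$. Its right-hand side is $\zeta_i(\tilde\rho_b)^r\,(E_i^*(\tilde\rho_b),E_i(\tilde\rho_b),0)$. Hence $\delta_r\lambda_b=e_b\,\zeta_i(\tilde\rho_b)^r$, where $e_b=E_i+O(\eps)$ is nonzero and independent of $r$. It follows that
\[
\sum_{i(b)\in I}\frac{\partial P}{\partial X_b}(\lambda_1,\dots,\lambda_n)\;e_b\;\zeta_{i(b)}(\tilde\rho_b)^r=0\qquad(r\in\N).
\]
The coefficients are nonzero by minimality, so this contradicts \eqref{eq:exp} provided that the bases $\zeta_{i(b)}(\tilde\rho_b)$ are distinct. For different values of $i(b)$, their constant terms differ. For a fixed value $i$, we have $\zeta_i'\neq0$, and it suffices to distinguish the $\tilde\rho_b$. By Lemma~\ref{lem:short}, $(A,B)=(\sA_i,\Lambda_i)+O(\eps^2)$, and the coefficient of $\eps^3$ in $\tilde\rho_b$ is
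\[
\frac{\rho(\rho^2-1)}{3\sqrt{\Lambda_i}}\sum_j(2l_j+1)\,\omega_j^3.
\]
By the choice of $\omega$, this coefficient determines $(l_1,\dots,l_{d-2})$, and hence the label.
\end{proof}

\appendix
\section{Separation of variables and the disk}\label{sec:sep}

Let $p_1>\dots>p_d>p_{d+1}=0$ and $\Pi(\xi)=\prod_{j\leq d}(p_j-\xi)$. Ellipsoidal coordinates on $\{\sum x_j^2/p_j<1\}$ are the roots $\xi_j\in\op p_{j+1},p_j\cl$ of $\sum x_i^2/(p_i-\xi)=1$. A product $\prod Y_j(\xi_j)$ solves the Helmholtz equation with eigenvalue $\lambda$ when its factors solve
\[
4\Pi\,Y''+2\Pi'\,Y'+\Pcal\,Y=0
\]
for a common polynomial $\Pcal(\xi)=\lambda(-\xi)^{d-1}+\cdots$ of degree at most $d-1$.

A \emph{label} is a tuple $(l_1,\dots,l_d)\in\N^d$. Write $l_j=2n_j+\sigma_j$ with $\sigma_j\in\{0,1\}$. The label requires that, on each interval $\op p_{j+1},p_j\cl$, there be a solution $Y_j$ that has $n_j$ zeros, has Frobenius exponent $\sigma_i/2$ at each endpoint $p_i\neq0$, and satisfies the chosen boundary condition at $0$. Klein's oscillation theorem states that exactly one real $\Pcal$ meets these conditions. By the associated expansion theorem, the products, extended with parity $\sigma_j$ in $x_j$, form an orthogonal basis of eigenfunctions. See \cite{Volkmer} for both results.

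The endpoint conditions amount to $d$ analytic equations for the $d$ coefficients of $\Pcal$. By Green's formula, their Jacobian is a nonzero multiple of
\begin{equation}\label{eq:jac}
\int\prod_{i<j}(\xi_i-\xi_j)\prod_j\frac{Y_j(\xi_j)^2\,d\xi_j}{\sqrt{|\Pi(\xi_j)|}}>0.
\end{equation}
Hence $\Pcal$, and in particular $\lambda$, is analytic in $p$ for each label.

Let $d=2$ and $p=((1+\rho)^2,(1-\rho)^2)$, and denote the eigenvalue by $\Lambda$. The substitution $\xi=1+\rho^2-2\rho\cos2\vt$ gives Mathieu's equation $Y''+(A-2q\cos2\vt)Y=0$ with $q=\rho\Lambda$. On the first interval $\vt$ is real, and the conditions say that $A=A_\alpha(q)$, for a type $\alpha$ determined by $(n_1,\sigma_1,\sigma_2)$. On the second interval $\vt=\ii\mu$, and the boundary $\xi=0$ is at $e^{-2\mu}=\rho$. This is the description used in \S\ref{sec:radial}.

The labelled eigenvalues are analytic on $\op0,1\cl$, so the nonzero ones are the restrictions of the branches. Suppose that two branches of the same type agree at some $\rho\in\op0,1\cl$. They then have the same radial function. This function cannot vanish together with its derivative, so the boundary conditions agree, and then the labels agree. Thus different branches of the same type are different functions.

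Finally, the value $t=\Lambda(0)$ of a branch is a nonzero eigenvalue of the unit disk, so $\sqrt t$ is a zero of $J_n$ or of $J_n'$ for some integer $n$. Siegel \cite{Siegel} proved that $J_n(x)$ and $J_n'(x)$ are algebraically independent whenever $x\neq0$ is algebraic. Hence $t$ is transcendental.

\begin{thebibliography}{99}

\bibitem{DS} M. Dimassi and J. Sj\"ostrand, \emph{Spectral asymptotics in the semi-classical limit}, London Math. Soc. Lecture Note Ser. 268, Cambridge University Press, 1999.

\bibitem{FHL} O. F\"urst, E.-M. Hekkelman and M. Leimbach, \emph{Generic properties of the Laplace spectrum and eigenfunctions}, arXiv:2610.40859.

\bibitem{GMS} A. Gorsky, A. Milekhin and N. Sopenko, \emph{Bands and gaps in Nekrasov partition function}, arXiv:1712.02936.

\bibitem{HJ} L. Hillairet and C. Judge, \emph{Generic simplicity of ellipses}, J. Spectr. Theory 16 (2026), 875--915; arXiv:2403.07377.

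\bibitem{Jones} R. S. Jones, \emph{The fundamental Laplacian eigenvalue of the ellipse with Dirichlet boundary conditions}, arXiv:1802.07768.

\bibitem{Kato} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem{LZ} X. Liu and L. Zhang, \emph{Hearing the shape of an ellipse from the first two eigenvalues}, arXiv:2612.16998.

\bibitem{Mumford} D. Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, Chapter 28, \url{https://dlmf.nist.gov/28}.

\bibitem{PS} Y. Privat and M. Sigalotti, \emph{The squares of the Laplacian-Dirichlet eigenfunctions are generically linearly independent}, ESAIM Control Optim. Calc. Var. 16 (2010), 794--805.

\bibitem{Siegel} C. L. Siegel, \emph{\"Uber einige Anwendungen diophantischer Approximationen}, Abh. Preuss. Akad. Wiss., Phys.-Math. Kl. (1929), no.~1.

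\bibitem{Uh} K. Uhlenbeck, \emph{Generic properties of eigenfunctions}, Amer. J. Math. 98 (1976), 1059--1078.

\bibitem{Volkmer} H. Volkmer, \emph{Multiparameter eigenvalue problems and expansion theorems}, Lecture Notes in Math. 1356, Springer, 1988.

\end{thebibliography}
\end{document}
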